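\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\usepackage[final]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\MC}{\mathcal C}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\tn}{tn}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Saint-Venant inequalities up to the buckling load]{Fourth order Saint-Venant inequalities up to the buckling load: all dimensions, sign-changing loads, and positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Among clamped plates of given volume carrying a load of magnitude at most one, the uniformly loaded ball has the largest compliance and the largest total deflection. We prove this in every dimension $N\ge2$, for every tension and for every compression below the buckling load of the ball. This completes the proof of a conjecture of Ashbaugh, Bucur, Laugesen and Leylekian, which under compression was known for $N\le16$ by a computer-assisted argument.

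The result holds also on the sphere, for plates of at most half the total volume, and it has an analogue under Ricci curvature bounds. In Euclidean space the ball remains optimal for loads constrained in any Lebesgue norm between $L^2$ and $L^\infty$. The proofs rest on a transport form of the isoperimetric inequality and need no machine computation. Hyperbolic space and larger spherical plates are not covered.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $\Om$ be an open set of finite volume in $\R^N$ or in the unit sphere $\Sph^N$, where $N\ge2$. A plate of shape $\Om$, clamped along its edge and carrying a transverse load $\rho$, has deflection $u=u_{\Om,\rho}$ governed by
\begin{equation}\label{plate}
\begin{cases}
\Delta^2u+\tau\Delta u=\rho&\text{in }\Om,\\
u=\frac{\partial u}{\partial n}=0&\text{on }\partial\Om.
\end{cases}
\end{equation}
Positive $\tau$ represents lateral compression and negative $\tau$ represents tension. The plate is stable while $\tau$ stays below its buckling load $\Lambda_1(\Om)$. We measure its response by the \emph{compliance} and the \emph{total deflection},
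\[
\MC(\Om,\rho)=\int_\Om\rho\,u_{\Om,\rho}\,dV\qquad\text{and}\qquad\int_\Om|u_{\Om,\rho}|\,dV.
\]
For $\rho\equiv1$ the compliance is called the mean deflection. Write $\Om^*$ for a ball with the volume of $\Om$. Ashbaugh, Bucur, Laugesen and Leylekian \cite{ABLL} conjectured that in Euclidean space, under compression,
\begin{equation}\label{conj}
\MC(\Om,\rho)\le\MC(\Om^*,1)\qquad\text{whenever }|\rho|\le1.
\end{equation}
For membranes this is Saint-Venant's inequality, proved by symmetrizing $|u|$. A plate deflection can change sign, and then $|u|$ generally has infinite bending energy.

\subsection*{Earlier results}
The main theorem of \cite{ABLL} gives \eqref{conj} for $\rho\equiv1$ and $\tau=0$, in Euclidean, spherical and hyperbolic spaces. In the plane, that paper also treats $\rho\equiv1$ with small $\tau>0$, and variable $\rho$ with $\tau=0$. Freitas and Leylekian \cite{FL} handled constant load under tension.

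The strongest previous result on \eqref{conj} is due to Mortazavi \cite{Mor}. He proves it in $\R^N$, together with the bound on total deflection, for all $\tau\le0$, and for all $\tau<\Lambda_1(\Om^*)$ provided $N\le16$. When $\tau\neq0$ his proof relies on computer verification. His introduction also describes two results for $\tau=0$: He treated sign-changing loads in $\R^N$ for $N\ge3$, and Ibrahim compared a load with its rearrangement, for loads of any sign on $\R^2$ and $\Sph^2$ and for nonnegative loads on all space forms.

\subsection*{New results}

\subsubsection*{Bounded loads, all compressions, all dimensions --- Theorem \ref{th:main}}
Inequality \eqref{conj} holds in $\R^N$ for every $N\ge2$ and every $\tau<\Lambda_1(\Om^*)$, and the compliance on the left may be replaced by the total deflection. The same is true on $\Sph^N$ when $\Om$ has at most half the volume of the sphere. In particular, caps minimize the buckling load among such spherical sets.

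\subsubsection*{Unbounded loads, Euclidean space --- Theorem \ref{th:q}}
For the same $N$ and $\tau$, the ball maximizes compliance when the load is normalized in $L^{q'}$, for any $2\le q'\le\infty$.

\subsubsection*{Variable curvature --- Theorem \ref{th:ricci}}
The inequalities of Theorem \ref{th:main} extend to manifolds with Ricci curvature bounded below by $0$ or by $N-1$.

\subsection*{Methods and related literature}
Two classical problems are contained in these statements. One is Rayleigh's conjecture on the fundamental tone of a clamped plate. It was proved by Nadirashvili \cite{Nad} and Ashbaugh--Benguria \cite{AB} for $N=2,3$, by Suragan \cite{Sur} and Dai--Sun--Zhang \cite{DSZray} for $N=4,5$, and in \cite{DSZray} for $N\ge6$. The other is the P\'olya--Szeg\H{o} conjecture on the buckling load in $\R^N$. It was proved by Tang--Zhang \cite{TZ} in the plane and by Dai--Sun--Zhang \cite{DSZbuck} in all dimensions; see \cite{Mor} for independent work of S.~Zhang. We do not use these theorems, and our argument gives a common proof of both.

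From \cite{TZ,DSZbuck,Mor} comes the strategy of adding a divergence to the energy and passing to a function of $|u|$ and $|\nabla u|$. We use the divergence of $h(u)\nabla u$ and the function $\frac12|\nabla u|^2+H(u)$, where $H'=h$. With $h$ a square root, both appear in the case $\tau=0$ of \cite[Section 4]{Mor}. We also assign radii to level sets according to their volume, as in the method of Bossel and Daners \cite{Dan}.

Two further ingredients make the proof uniform in the dimension. First, we couple the plate to the radial interval by optimal transport and apply the isoperimetric inequality to the Kantorovich potential (Theorem \ref{th:transport}). This permits a radial integration by parts on $|u|$ and $|\nabla u|$ simultaneously, although their level sets differ. Second, we build $h$ from the distribution function of the trial function itself. The error terms then have a sign because the optimal coupling is monotone. The Euclidean proof consists of Sections \ref{sec:basic}, \ref{sec:mono}, \ref{sec:end} and Appendix \ref{app:transport}.

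\section{\bf Results: all tensions and compressions, in Euclidean space and on the sphere}\label{sec:results}

Let $M$ be $\R^N$ or $\Sph^N$, with $N\ge2$, and let $\kappa=0$ or $1$ be its curvature. Throughout, $\Om\subset M$ is a nonempty open set of finite volume, and on the sphere we assume
\[
V(\Om)\le\tfrac12V(\Sph^N).
\]
No boundedness, connectedness or regularity is required. Put
\[
\E(u)=\int_\Om\big(|\Delta u|^2-\tau|\nabla u|^2\big)\,dV,\qquad
\Lambda_1(\Om)=\inf_{0\not\equiv u\in H^2_0(\Om)}\frac{\int_\Om|\Delta u|^2\,dV}{\int_\Om|\nabla u|^2\,dV}.
\]
If $\tau<\Lambda_1(\Om)$ then $\E$ is coercive. Problem \eqref{plate} then has a unique weak solution in $H^2_0(\Om)$ for each $\rho\in L^2(\Om)$, and $\MC(\Om,\rho)=\E(u_{\Om,\rho})$.

\subsection{Bounded loads}

\begin{theorem}[Ball maximizes compliance and total deflection]\label{th:main}
One has $\Lambda_1(\Om)\ge\Lambda_1(\Om^*)$. If $-\infty<\tau<\Lambda_1(\Om^*)$ and $\rho:\Om\to[-1,1]$ is measurable, then
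\begin{equation}\label{main}
\MC(\Om,\rho)\le\int_\Om|u_{\Om,\rho}|\,dV\le\MC(\Om^*,1).
\end{equation}
The second inequality is an equality exactly when $\Om$ is a geodesic ball minus a set of $H^2$-capacity zero and either $\rho=1$ a.e.\ or $\rho=-1$ a.e.
\end{theorem}

This is the whole range of $\tau$ in which the ball is stable. The mean deflection $\int_\Om u_{\Om,\rho}\,dV$ obeys the same bound.

\subsection{Unbounded loads}
For $1\le q\le2$, with conjugate exponent $q'$, let
\[
\gamma_q(\Om)=\inf_{0\not\equiv u\in H^2_0(\Om)}\frac{\E(u)}{\|u\|_q^2}.
\]
Since $\MC(\Om,\rho)=\sup_u(\int\rho u\,dV)^2/\E(u)$, the largest compliance over loads with $\|\rho\|_{q'}\le1$ equals $1/\gamma_q(\Om)$.

\begin{theorem}[Ball maximizes compliance for loads in $L^{q'}$]\label{th:q}
Let $M=\R^N$, $1\le q\le2$ and $\tau<\Lambda_1(\Om^*)$. Then $\gamma_q(\Om)\ge\gamma_q(\Om^*)$, with equality exactly when $\Om$ is a ball minus a set of $H^2$-capacity zero.
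\end{theorem}

The case $q=2$ says that the ball has the lowest fundamental tone under every tension and every compression short of buckling. For $\tau=0$, Bucur and Laugesen \cite{BL} proved the planar case, and the higher dimensional case is part of their Conjecture 3.

\subsection{Ricci curvature bounds}
Let $X$ be a complete connected Riemannian manifold of dimension $N\ge2$ satisfying one of the following conditions.
\begin{itemize}
\item $\Ric\ge0$, and $X$ has asymptotic volume ratio $\theta>0$. In this case put $M=\R^N$.
\item $\Ric\ge N-1$. In this case put $M=\Sph^N$ and $\theta=V(X)/V(\Sph^N)$.
\end{itemize}

\begin{theorem}[Comparison with a model ball]\label{th:ricci}
Let $\Om\subset X$ be nonempty, open and bounded, with $V(\Om)\le V(X)/2$. Let $B\subset M$ be a ball of volume $V(\Om)/\theta$. Then $\Lambda_1(\Om)\ge\Lambda_1(B)$, and for $\tau<\Lambda_1(B)$ and $|\rho|\le1$,
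\[
\MC(\Om,\rho)\le\int_\Om|u_{\Om,\rho}|\,dV\le\theta\,\MC(B,1).
\]
\end{theorem}

\subsection{The underlying inequality}
The isoperimetric defect of a function is
\[
\Def(u)=\int_0^\infty\Big(\Per\{|u|>t\}-\Per\big(\{|u|>t\}^*\big)\Big)\,dt,
\]
where $\Per$ denotes perimeter. The integrand is nonnegative by the isoperimetric inequality.

\begin{proposition}\label{pr:core}
Let $\tau<\Lambda_1(\Om^*)$. Take $1\le q\le2$ if $M=\R^N$ and $q=1$ if $M=\Sph^N$. Let $\gamma>0$ be the minimum of $\E(U)/\|U\|_q^2$ over nonzero \emph{radial} $U\in H^2_0(\Om^*)$. There is a constant $c_0>0$ such that
\begin{equation}\label{core}
\E(u)\ge\gamma\|u\|_q^2+c_0\Def(u)^2,\qquad u\in H^2_0(\Om).
\end{equation}
\end{proposition}

\section{\bf The radial minimizer and the basic energy estimate}\label{sec:basic}

We work under the hypotheses of Proposition \ref{pr:core}. Let $R$ be the radius of $\Om^*$, so that $R\le\pi/2$ on the sphere. Put $\sn r=\tn r=r$ if $\kappa=0$, and $\sn r=\sin r$, $\tn r=\tan r$ if $\kappa=1$. The perimeter of a ball, the radial measure and the radial divergence are
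\[
I(r)=|\Sph^{N-1}|\sn^{N-1}r,\qquad dm=I\,dr,\qquad Df=\frac{(If)'}I=f'+\frac{N-1}{\tn r}f.
\]
On functions of several variables, $D$ acts in $r$.

\subsection*{The radial minimizer}
Let $U$ be a radial minimizer with $\|U\|_q=1$. Replacing $U$ by $\int_r^R|U'|$, as Nadirashvili \cite{Nad} does, preserves $\E$ and does not decrease $|U|$. So we may assume $P=-U'\ge0$. The Euler--Lagrange equation is
\[
\Delta^2U+\tau\Delta U=\gamma U^{q-1}.
\]
For $q=1$ the right side is the constant $\gamma$, because $U$ also minimizes $\E(U)/(\int U\,dV)^2$ among radial functions. By elliptic regularity, $U$ is $C^4$ on the closed ball and smooth wherever it is positive. Define
\[
\Phi(r)=\frac\gamma{I(r)}\int_0^rU^{q-1}\,dm,\qquad y=\frac P{\sn r},\qquad\ell=\frac\Phi{\sn r}>0.
\]
The functions $y$ and $\ell$ are smooth and even near $r=0$. Integration gives
\begin{equation}\label{first}
(DP)'+\tau P=-\Phi,\qquad\int_0^R\Phi P\,dm=\int_0^RU\,D\Phi\,dm=\gamma.
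\end{equation}
In terms of the operator
\[
Lf=\frac{\big(D(f\sn r)\big)'}{\sn r}=f''+\frac{N+1}{\tn r}f'-N\kappa f,
\]
we therefore have
\begin{equation}\label{system}
Ly=-(\ell+\tau y),\qquad L\ell=-\mu y,\qquad\text{where }\mu=\gamma(q-1)U^{q-2},
\end{equation}
the second equation holding where $U>0$. If $y$ and $y'$ both vanished at a point of $[0,R]$, the first equation would give $y''<0$ there, which is impossible since $y\ge0$. Hence
\begin{equation}\label{positive}
y>0\ \text{ and }\ U>0\ \text{ on }[0,R),\qquad y(R)=0,\qquad y'(R)<0.
\end{equation}
The proof will be expressed through the following smooth functions on $[0,R)$:
\[
w=\frac\ell y=\frac\Phi P,\qquad g=-\frac{y'}y,\qquad j=\frac g{\tn r},\qquad k=j+\kappa.
\]
The first equation in \eqref{system} becomes a Riccati equation, which we record in two forms:
\begin{gather}
Dg-g^2+2k=w+\tau+(2-N)\kappa,\label{ric1}\\
j'\tn r=j(j-\kappa)\tn^2r-(N+2)j+w+\tau-N\kappa.\label{ric2}
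\end{gather}

\begin{lemma}\label{le:w}
On $[0,R)$, the function $w$ is nondecreasing and $w+\tau>0$.
\end{lemma}

\begin{proof}
Positivity is clear if $\tau\ge0$. If $\tau<0$, then $\zeta=\ell+\tau y$ satisfies $(L+\tau)\zeta=-\mu y\le0$ and $\zeta(R)>0$. The operator $L+N\kappa$ is the radial Laplacian in dimension $N+2$, so $\zeta>0$ by the maximum principle.

Next let $A=(y\ell'-\ell y')\sn^{N+1}r=y^2w'\sn^{N+1}r$. Then $A(0)=0<A(R)$ and
\[
A'=\big(w(w+\tau)-\mu\big)\,y^2\sn^{N+1}r.
\]
Suppose $A<0$ on a maximal interval, so that $A$ vanishes at both of its ends. On that interval $w(w+\tau)$ decreases, while $\mu$ is nondecreasing because $1\le q\le2$. Thus $A'$ cannot be negative at one point and positive at a later one, a contradiction.
\end{proof}

\subsection*{The basic energy estimate}
It suffices to prove \eqref{core} for $u\in C_c^\infty(\Om)$ with $\|u\|_q=1$. Indeed, the inequality is homogeneous, and $\Def$ is lower semicontinuous under convergence in $L^1(\Om)$, by Fatou's lemma and the lower semicontinuity of perimeter.

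Fix such a $u$ and write $p=|\nabla u|$. The support $\omega$ of $u$ has the volume of a ball of radius $a<R$. A \emph{coupling} is a measure $\Pi$ on $\omega\times[0,a]$ with marginals $V$ and $m$. In integrals against $\Pi$, radial functions are evaluated at $r\in[0,a]$, and functions of a level $t$ are evaluated at $t=|u(x)|$.

Let $h:\R\to\R$ be odd, nondecreasing and locally absolutely continuous, and put
\[
H(t)=\int_0^th,\qquad Q=\tfrac12p^2+H(u).
\]
Since $H$ is even and $C^1$, the function $Q$ is $C^1$ even across the nodal set of $u$.

\begin{lemma}\label{le:basic}
Let $G(r,t)$ be Lipschitz on $[0,a]\times[0,\max|u|]$, with $G(r,0)=0$. Assume it has a left derivative in $r$, and a derivative $G_t\ge0$ for $t>0$. If $\Pi$ is a coupling that minimizes the integral of
\[
F(x,r)=g(r)Q(x)+G(r,|u(x)|),
\]
then
\begin{equation}\label{basic}
\E(u)\ge\int\Big[(w+\kappa+2h'-2k)p^2+2H\,Dg-Nh^2+2DG-2G_t\,p\Big]\,d\Pi.
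\end{equation}
\end{lemma}

\begin{proof}
Let $S=\nabla^2u+h(u)\,\mathrm{Id}$. We have $\int h(u)\Delta u=-\int h'(u)p^2$; if $h'$ is unbounded, truncate it and use monotone convergence. Together with Bochner's formula
\begin{equation}\label{bochner}
\int|\Delta u|^2\,dV=\int\big(|\nabla^2u|^2+(N-1)\kappa p^2\big)\,dV,
\end{equation}
this gives
\[
\E(u)=\int_\omega\Big[|S|^2+\big(2h'+(N-1)\kappa-\tau\big)p^2-Nh^2\Big]\,dV.
\]
Because $\nabla Q=S\nabla u$, for every $r$ we have
\[
|S|^2\ge2|g||\nabla Q|-g^2p^2\ge2|\nabla_xF|-2G_t\,p-g^2p^2.
\]
Here $\nabla_xF$ exists off the null set $\{u=0,\ \nabla u\ne0\}$. By Theorem \ref{th:transport},
\[
2\int|\nabla_xF|\,d\Pi\ge2\int DF\,d\Pi=\int\big[(p^2+2H)\,Dg+2DG\big]\,d\Pi.
\]
Combine the last three displays and simplify the coefficient of $p^2$ by \eqref{ric1}.
\end{proof}

It remains to choose $h$ and $G$. We use the following notation from Appendix \ref{app:transport}. The radius of $\{|u|>t\}^*$ is $r_t$. The decreasing rearrangement of $|u|$, as a function on $[0,a]$, is $u^*$, and $v=-(u^*)'$. The map $s:\omega\to[0,a]$ carries $V$ to $m$ and satisfies $|u|=u^*\circ s$ a.e.

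\section{\bf Proof of Proposition \ref{pr:core} --- Euclidean space, and the sphere with $\tau\ge N$}\label{sec:mono}

\subsubsection*{\sc Step 1 --- monotonicity of the radial functions}
Put $\chi=\Phi/U^{q-1}$. We claim there is an $\e\in[0,1)$, independent of $u$, such that $\e+\kappa>0$ and
\begin{equation}\label{mono}
g\text{ is strictly increasing},\qquad K=2k-\e w\ \text{ and }\ \chi\ \text{ are nondecreasing.}
\end{equation}
Since $g(0)=0$, this implies $g\ge0$ and $k\ge0$.

In Euclidean space $k=j$, and \eqref{ric2} gives $k(0)=(w(0)+\tau)/(N+2)>0$. Differentiating \eqref{ric2} yields
\[
\big(r^{N+3}y^2k'\big)'=r^{N+2}y^2\big(2rk^2+w'\big).
\]
By Lemma \ref{le:w}, therefore, $y^2k'\ge cr$ on $(0,R)$ for some $c>0$. On the other hand $y^2w'=y\ell'-\ell y'\le Cr$. Hence $g=rk$ is strictly increasing, and $K$ is nondecreasing for small $\e>0$.

To treat $\chi$, use the variable $\xi=r^2/2$. Since $k=-d(\log y)/d\xi$ increases, $y$ is log-concave in $\xi$. Thus
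\[
\frac Uy=\int_0^{R^2/2-\xi}\frac{y(\xi+t)}{y(\xi)}\,dt
\]
is nonincreasing. It follows that $-rU'/U=r^2y/U$ is nondecreasing in $r$, and hence so is $U(tr)/U(r)$ for each $t\in(0,1)$. Therefore
\[
\chi(r)=\gamma r\int_0^1t^{N-1}\Big(\frac{U(tr)}{U(r)}\Big)^{q-1}dt
\]
is increasing.

On the sphere with $\tau\ge N$, take $\e=0$. By Lemma \ref{le:k}, both $j$ and $\ell$ are nondecreasing, and $j(0)=(w(0)+\tau-N)/(N+2)>0$. Since $g=j\tan r$ and $\chi=\ell\sin r$, we again get \eqref{mono}.

\subsubsection*{\sc Step 2 --- the load term}
Let $G^0(r,t)=\chi(r)t^q/q$. We need an inequality of Picone type: for all $z,t\ge0$,
\begin{equation}\label{picone}
wz^2-2G^0_t\,z+2DG^0\ge\frac{2\gamma}qt^q-\frac{2-q}q\Phi P.
\end{equation}
To verify it, put $\lambda=t/U$. Then $G^0_t=\Phi\lambda^{q-1}$, so the first two terms sum to at least $-\Phi P\lambda^{2q-2}$. Also $D\chi=\gamma+(q-1)\Phi P/U^q$, and so
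\[
2DG^0=\frac{2\gamma}qt^q+\frac{2q-2}q\Phi P\lambda^q.
\]
Now \eqref{picone} follows from Young's inequality $\lambda^{2q-2}\le\frac{2q-2}q\lambda^q+\frac{2-q}q$.

Take $(z,t)=(p,|u|)$ and integrate. By \eqref{first} and $\|u\|_q=1$, every coupling satisfies
\begin{equation}\label{load1}
\int\big(wp^2-2G^0_t\,p+2DG^0\big)\,d\Pi\ge\gamma.
\end{equation}
Take instead $(z,t)=(v,u^*)$ and integrate against $m$. The terms containing $G^0$ form an exact derivative with zero boundary values, and we obtain
\begin{equation}\label{load2}
\int_0^awv^2\,dm\ge\gamma.
\end{equation}

\subsubsection*{\sc Step 3 --- a multiplier adapted to $u$}
Apply Lemma \ref{le:basic} with
\[
G=(1-\e)G^0,\qquad h(t)=\int_0^tk(r_{t'})\,dt'\quad(t\ge0).
\]
Then $h'(u)p^2=k(s)p^2$ a.e. By \eqref{basic} and \eqref{load1},
\[
\E(u)\ge(1-\e)\gamma+\int\Big[\big(\e w(r)+\kappa+2k(s)-2k(r)\big)p^2+2H\,Dg(r)-Nh^2\Big]\,d\Pi.
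\]
Put $Z=Dg+K$. Using $p^2=2Q-2H$, we regroup the terms as follows:
\begin{equation}\label{regroup}
\begin{split}
\E(u)\ge(1-\e)\gamma&+\int_\omega\Big[\big(\e w(s)+\kappa\big)p^2+2H\,Dg(s)-Nh^2\Big]\,dV\\
&+2\int\big(Z(r)-Z(s)\big)H\,d\Pi+2\int\big(K(s)-K(r)\big)Q\,d\Pi.
\end{split}
\end{equation}

\subsubsection*{\sc Step 4 --- the last two integrals are nonnegative}
By \eqref{ric1}, $Z=g^2+(1-\e)w+\text{const}$, which is nondecreasing. Hence the integral containing $Z$ is nonnegative, by Lemma \ref{le:rearr}(a).

For the integral containing $K$, fix $c\in(0,a)$ and consider
\[
A_c=\{(x,r):r\le c<s(x)\},\qquad A_c'=\{(x,r):s(x)\le c<r\}.
\]
These sets have equal $\Pi$-measure, because $r$ and $s$ have the same distribution. Let $(x,r)\in A_c$ and $(x',r')\in A'_c$ lie in the support of $\Pi$, with $x$ and $x'$ outside the null set where $|u|\ne u^*\circ s$. Then $r<r'$ and $|u(x)|\le|u(x')|$. The monotonicity \eqref{cyclic} of the optimal coupling says that
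\[
\big(g(r')-g(r)\big)\big(Q(x)-Q(x')\big)\ge\frac{1-\e}q\big(\chi(r')-\chi(r)\big)\big(|u(x')|^q-|u(x)|^q\big)\ge0.
\]
So $Q(x)\ge Q(x')$, and therefore $\int_{A_c}Q\,d\Pi\ge\int_{A'_c}Q\,d\Pi$. Multiplying by $K'(c)\ge0$ and integrating in $c$ gives $\int(K(s)-K(r))Q\,d\Pi\ge0$.

\subsubsection*{\sc Step 5 --- the radial terms form a square}
Let $h_*=h\circ u^*$, so that $h_*'=-kv$ and $h_*(a)=0$. Since $D(\tn r)=N+\kappa\tn^2r$ and $k\tn r=g+\kappa\tn r$, integration by parts gives
\begin{align*}
\int_0^aH(u^*)\,Dg\,dm&=\int_0^agh_*v\,dm,\\
\int_0^a(N+\kappa\tn^2r)h_*^2\,dm&=2\int_0^a(g+\kappa\tn r)h_*v\,dm.
\end{align*}
Insert these identities in \eqref{regroup}, and apply Lemma \ref{le:rearr}(b) with the weight $\e w+\kappa$. With $c_0=(\e w(0)+\kappa)/V(\Om)$, the result is
\begin{equation}\label{square}
\E(u)\ge(1-\e)\gamma+\e\int_0^awv^2\,dm+\kappa\int_0^a(v-h_*\tn r)^2\,dm+c_0\Def(u)^2.
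\end{equation}
In view of \eqref{load2}, this proves \eqref{core}.\qed

\section{\bf Proof of Proposition \ref{pr:core} --- the sphere with $\tau<N$}\label{sec:weak}

In this range $g$ need not be increasing, so Step 4 above is unavailable. We instead choose $h$ independently of $u$ and estimate the integrand of \eqref{basic} pointwise. Recall that $q=1$ here, so $D\Phi=\gamma$.

\subsubsection*{\sc Step 1 --- the multiplier}
Let $h_0=y\cos r=P\cot r$, so that $h_0'=-kP$. Lemmas \ref{le:k} and \ref{le:est} show that $k$ is positive and nondecreasing, and that
\begin{equation}\label{facts}
\begin{gathered}
w\ge2,\qquad k\le w,\qquad k-k(0)\le\frac w2,\\
k'\le-\frac w2\,\frac{h_0'}{h_0},\qquad(wh_0)'\le-\frac{2wP}{N+2}.
\end{gathered}
\end{equation}
Define $h$ on $[0,U(0)]$ by $h(U(\varrho))=h_0(\varrho)$, so that $h'(U(\varrho))=k(\varrho)$. Continue $h$ with constant slope $k(0)$ beyond $U(0)$, and extend it to be odd. The product $hh'$ is locally bounded, because $h_0k=-h_0'\cot r$ is bounded on $(0,R)$. Set
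\[
\e=\frac1{N+2},\qquad\widetilde w=w-\e\ge\frac78w.
\]
For $0<r<R$ and $t>0$, write
\[
\eta=h(t)\tan r,\qquad\lambda=\frac\eta{P(r)}=\frac{h(t)}{h_0(r)},\qquad\delta=k(r)-h'(t).
\]
By \eqref{facts}, $2\delta\le w\le\widetilde w+1$. We claim also that
\begin{equation}\label{delta}
0\le\delta\le\widetilde w\Big(1-\frac1\lambda\Big)\ \text{ if }\lambda\ge1,\qquad
0\le-\delta\le\frac w2\Big(\frac1\lambda-1\Big)\ \text{ if }\lambda<1.
\end{equation}

Let $\varrho=U^{-1}(t)$, or $\varrho=0$ if $t\ge U(0)$. Then $\delta=k(r)-k(\varrho)$. If $\lambda\ge1$ then $\varrho\le r$. Since $w$ is nondecreasing, \eqref{facts} gives
\[
0\le\delta\le\frac w2\min(\log\lambda,1)\le\frac w2\cdot\frac e{e-1}\Big(1-\frac1\lambda\Big)\le\widetilde w\Big(1-\frac1\lambda\Big).
\]
If $\lambda<1$ then $\varrho>r$. In that case integrate $k'\le\frac12wh_0\,(1/h_0)'$ from $r$ to $\varrho$, using that $wh_0$ decreases. This proves \eqref{delta}.

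\subsubsection*{\sc Step 2 --- the cost function}
Put
\[
b(r,t)=\widetilde wP+(1-\delta)\eta,\qquad G(r,t)=\int_0^tb(r,t')_+\,dt'.
\]
This $G$ satisfies the hypotheses of Lemma \ref{le:basic}. Writing $b_+=b+b_-$, we find
\[
G=\widetilde wPt+\tfrac12h^2\tan r-gH+\int_0^tb(r,t')_-\,dt'.
\]
The function $b\cot r=\widetilde wh_0+h(1+h'-k)$ is nonincreasing in $r$, because
\[
(\widetilde wh_0)'=(wh_0)'+\e kP\le0
\]
by \eqref{facts}. So the last term of $G$ is nonnegative and nondecreasing in $r$, and it contributes a nonnegative amount to $DG$. Consequently
\[
2DG\ge2t\,D(\widetilde wP)+Nh^2+\eta^2-2H\,Dg.
\]
Now \eqref{basic} yields
\begin{equation}\label{weak}
\E(u)\ge\int\Big[J+\e p^2-\widetilde wP^2+2|u|\,D(\widetilde wP)\Big]\,d\Pi,
\end{equation}
where
\[
J=(\widetilde w+1-2\delta)p^2-2b_+p+\eta^2+\widetilde wP^2.
\]

\subsubsection*{\sc Step 3 --- $J$ is nonnegative}
This is clear if $b\le0$. It is also clear on $\{u=0\}$, where $p=0$ a.e. Otherwise
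\[
J=\widetilde w(p-P)^2+(p-\eta)^2-2\delta p(p-\eta),
\]
and we need only consider the two cases in which $\delta(p-\eta)>0$. If $P\le\eta<p$, then \eqref{delta} shows that every term is nonnegative in the expansion
\[
J=(\widetilde w+1-2\delta)(p-\eta)^2+2\big(\widetilde w(\eta-P)-\delta\eta\big)(p-\eta)+\widetilde w(\eta-P)^2.
\]
If $p<\eta<P$, then \eqref{delta} gives
\[
2\delta p(p-\eta)\le w(P-\eta)(\eta-p)\le\frac w4(P-p)^2\le\widetilde w(P-p)^2.
\]

\subsubsection*{\sc Step 4 --- conclusion}
The function $D(\widetilde wP)=\gamma-\e DP$ is nondecreasing, since $(DP)'=-(w+\tau)P\le0$. By Lemma \ref{le:rearr}(a) and $\|u\|_1=1$,
\[
\int|u|\,D(\widetilde wP)\,d\Pi\ge\int_0^au^*(\gamma-\e DP)\,dm=\gamma-\e\int_0^aPv\,dm.
\]
Also $\int_0^awP^2\,dm\le\gamma$, by \eqref{first}. Hence \eqref{weak} implies
\[
\E(u)\ge\gamma+\e\Big(\int_\omega p^2\,dV-\int_0^av^2\,dm\Big)+\e\int_0^a(v-P)^2\,dm.
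\]
Lemma \ref{le:rearr}(b) now gives \eqref{core} with $c_0=\e/V(\Om)$.\qed

\section{\bf Proofs of Theorems \ref{th:main}--\ref{th:ricci}, and open problems}\label{sec:end}

\subsection*{The inequalities}
Proposition \ref{pr:core} shows that $\E\ge0$ on $H^2_0(\Om)$ for every $\tau<\Lambda_1(\Om^*)$. Thus $\Lambda_1(\Om)\ge\Lambda_1(\Om^*)$. It also shows that $\gamma_q(\Om)\ge\gamma$, and applying it to the ball gives $\gamma=\gamma_q(\Om^*)$.

When $q=1$ we have $u_{\Om^*,1}=U/\gamma$, and so $\MC(\Om^*,1)=1/\gamma$. If $|\rho|\le1$, then $u=u_{\Om,\rho}$ satisfies
\begin{equation}\label{chain}
\gamma\|u\|_1^2\le\E(u)=\int_\Om\rho u\,dV\le\|u\|_1,
\end{equation}
which proves \eqref{main}.

\subsection*{The equality cases}
Suppose equality holds in Theorem \ref{th:main} or \ref{th:q}. Then some nonzero $u\in H^2_0(\Om)$ satisfies $\E(u)=\gamma\|u\|_q^2$. This follows from \eqref{chain} in the first case, and from compactness of the imbedding $H^2_0(\Om)\subset L^q(\Om)$ in the second. By \eqref{core}, $\Def(u)=0$.

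By the equality case of the isoperimetric inequality, there are levels $t_i\searrow0$ such that $\{|u|>t_i\}$ agrees up to a null set with a nonempty open ball $B^i$. These balls are nested. On $B^i$ the Sobolev function $\max(-t_i,\min(u,t_i))$ takes only the values $\pm t_i$, so it is constant. After changing the sign of $u$ (and of $\rho$) if necessary, we have $u>t_i$ a.e.\ on $B^i$ for all $i$.

The union $B'$ of the $B^i$ is a ball of some radius $R'\le R$. Since $u$ vanishes a.e.\ outside it, $u\in H^2_0(B')$. Proposition \ref{pr:core} applied to $B'$ shows that the radial minimum for $B'$ is at most $\gamma$. If $R'<R$, the nonincreasing radial minimizer for $B'$, centered and extended by zero, would then be a radial minimizer for $\Om^*$ violating \eqref{positive}. Hence $R'=R$.

Thus $\Om$ and $B'$ differ by a null set, and $\Om\subset B'$ because $\Om$ is open. The quasicontinuous representative of $u$ is at least $t_i$ quasi-everywhere on $B^i$, and it vanishes quasi-everywhere outside $\Om$; see \cite[Chapter 6]{AH}. So $B'\setminus\Om$ has $H^2$-capacity zero. In Theorem \ref{th:main}, equality in \eqref{chain} further gives $\rho u=|u|$, whence $\rho=1$ a.e.

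Conversely, deleting a relatively closed set of $H^2$-capacity zero from a ball does not change $H^2_0$, so equality does hold in the stated cases.\qed

\subsection*{Manifolds}
In Theorem \ref{th:ricci}, divide volume and perimeter on $X$ by $\theta$. With this normalization, a bounded set of volume $m([0,r])$ has perimeter at least $I(r)$. This is Brendle's inequality \cite{Bre} when $\Ric\ge0$, and the L\'evy--Gromov inequality \cite[Appendix C]{Gro} when $\Ric\ge N-1$. Moreover, \eqref{bochner} holds with $\ge$ in place of equality. These two facts are the only information about the geometry of the ambient manifold that the proof of \eqref{core} uses. So \eqref{core} and \eqref{chain} hold for the normalized volume, with $\Om^*=B$, and the theorem follows.\qed

\subsection*{Open problem 1}
Extend Theorem \ref{th:main} to hyperbolic space, and to spherical sets of more than half the total volume. For $\rho\equiv1$ and $\tau=0$ both cases are in \cite{ABLL}. Our argument does not reach them. In hyperbolic space the square in \eqref{square} has coefficient $\kappa=-1$. For caps larger than a hemisphere, $k$ tends to $-\infty$ at the boundary.

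\subsection*{Open problem 2}
Extend Theorem \ref{th:q} to $q>2$, where Young's inequality in the proof of \eqref{picone} reverses, and to the sphere for $q>1$.

\appendix

\section{\bf Rearrangement, and a transport form of the isoperimetric inequality}\label{app:transport}

Let $u$, $p$, $\omega$ and $a$ be as in Section \ref{sec:basic}. We recall some standard facts. The rearrangement $u^*$ is Lipschitz on $[0,a]$, as a consequence of the coarea formula and the isoperimetric inequality, and $u^*(a)=0$. By Ryff's theorem \cite{Ryff}, there is a measure preserving map $s:(\omega,V)\to([0,a],m)$ with $|u|=u^*\circ s$ a.e. Only countably many levels of $|u|$ have positive volume, and $p=0$ a.e.\ on each of them. Hence $s(x)=r_{|u(x)|}$ a.e.\ on $\{p>0\}$. Similarly $r_{u^*(r)}=r$ wherever $v(r)>0$.

We also use the bathtub principle. Suppose $\Pi$ is a coupling and $A\subset\omega$ has volume $m([0,c])$. The restriction of $\Pi$ to $A\times[0,a]$ has second marginal at most $m$, and so
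\begin{equation}\label{bathtub}
\int_{A\times[0,a]}Z(r)\,d\Pi\ge\int_0^cZ\,dm
\end{equation}
for every nondecreasing $Z\in L^1(m)$.

The next lemma contains versions of the Hardy--Littlewood and P\'olya--Szeg\H{o} inequalities.

\begin{lemma}\label{le:rearr}
\textup{(a)} Let $Z$ and $\Psi$ be continuous and nondecreasing, with $\Psi(0)=0$. Every coupling satisfies
\[
\int Z(r)\Psi(|u|)\,d\Pi\ge\int_0^aZ\,\Psi(u^*)\,dm=\int_\omega Z(s)\Psi(|u|)\,dV.
\]
\textup{(b)} If $f$ is continuous and positive on $[0,a]$, then
\[
\int_\omega f(s)p^2\,dV\ge\int_0^afv^2\,dm+\frac{\min f}{V(\omega)}\Def(u)^2.
\]
\end{lemma}

\begin{proof}
For (a), apply \eqref{bathtub} to $A=\{|u|>t\}$ and integrate against $d\Psi(t)$.

For (b), let $\phi\ge0$ be a bounded Borel function. The coarea formula gives
\[
\int_\omega\phi(s)\big(p-v(s)\big)\,dV=\int_0^\infty\phi(r_t)\big(\Per\{|u|>t\}-I(r_t)\big)\,dt\ge0.
\]
Write $p^2-v^2=(p-v)^2+2v(p-v)$. The choice $\phi=fv$ shows that the last term contributes a nonnegative amount. The choice $\phi=1$ and Cauchy--Schwarz give $\int_\omega(p-v(s))^2\,dV\ge\Def(u)^2/V(\omega)$.
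\end{proof}

\begin{theorem}[Radial integration by parts along an optimal coupling]\label{th:transport}
Let $F:M\times[0,a]\to\R$ be Lipschitz, with $F(x,r)=0$ for $x\notin\omega$. Assume that for $x$ outside a null set, the gradient $\nabla_xF(x,r)$ and the left derivative $\partial_rF(x,r)$ exist for all $r\in(0,a)$. Then there is a coupling $\Pi$ minimizing $\int F\,d\Pi$, and every such coupling satisfies
\begin{equation}\label{transport}
\int DF\,d\Pi\le\int|\nabla_xF|\,d\Pi.
\end{equation}
Moreover, if $(x,r)$ and $(x',r')$ lie in the support of $\Pi$, then
\begin{equation}\label{cyclic}
F(x,r)+F(x',r')\le F(x,r')+F(x',r).
\end{equation}
\end{theorem}

\begin{proof}
We use Kantorovich duality for a continuous cost on compact metric spaces \cite[Chapter 1]{San}. It says that a minimizing coupling exists, and that there are functions $\varphi$ on $\omega$ and $\psi$ on $[0,a]$ with
\[
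\varphi(x)=\min_{r\in[0,a]}\big(F(x,r)-\psi(r)\big),\qquad\psi(r)=\min_{x\in\omega}\big(F(x,r)-\varphi(x)\big),
\]
such that $F=\varphi+\psi$ on the support of every minimizing coupling. This implies \eqref{cyclic}.

Both potentials are Lipschitz. Normalize them so that $\max\psi=0$, and extend $\varphi$ to $M$ by the first formula. The extension is Lipschitz and vanishes outside $\omega$. The function $F-\varphi-\psi$ is nonnegative on $M\times[0,a]$ and vanishes on the support of $\Pi$. Since the marginals of $\Pi$ are absolutely continuous, Rademacher's theorem shows that
\[
\nabla_xF=\nabla\varphi\qquad\text{and}\qquad\partial_rF\le\psi'\qquad\Pi\text{-a.e.}
\]
Consequently
\[
\int DF\,d\Pi\le\int_0^aD\psi\,dm+\int\frac{N-1}{\tn r}\,\varphi(x)\,d\Pi.
\]
The first term on the right equals $I(a)\psi(a)\le0$, because $I(0)=0$. In the second term, $(N-1)/\tn r=I'/I$ is positive and decreasing. Let $c_t$ be the radius of $\{\varphi>t\}^*$ for $t>0$. By the layer cake formula and \eqref{bathtub}, the second term is at most
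\[
\int_0^\infty I(c_t)\,dt\le\int_0^\infty\Per\{\varphi>t\}\,dt\le\int_\omega|\nabla\varphi|\,dV=\int|\nabla_xF|\,d\Pi.\qedhere
\]
\end{proof}

\section{\bf The radial functions on a spherical cap}\label{app:sphere}

Here $\kappa=1$, $q=1$ and $R\le\pi/2$. The function
\[
\ell(r)=\frac\gamma{\sin^Nr}\int_0^r\sin^{N-1}t\,dt
\]
is defined on all of $[0,\pi/2]$, and the equation $L\ell=0$ reads
\begin{equation}\label{ell}
(\ell'\sin^{N+1}r)'=N\ell\sin^{N+1}r.
\end{equation}
Put $\beta=(\ell'/\ell)\cot r$. Then
\begin{equation}\label{wprime}
w'=(j+\beta)\,w\tan r,\qquad(wy\cos r)'=(\ell\cos r)'=-(1-\beta)wP.
\end{equation}

\begin{lemma}\label{le:k}
The function $\ell$ is increasing, $\beta$ is nonincreasing, and $0<\beta\le N/(N+2)$. The functions $j$ and $k=j+1$ are nondecreasing on $[0,R)$.
\end{lemma}

\begin{proof}
Equation \eqref{ell} gives $\ell'>0$ for $r>0$, and
\[
\beta'\tan r=N-(N+2)\beta-\beta(1+\beta)\tan^2r,\qquad\beta(0)=\frac N{N+2}.
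\]
Suppose $\beta'(r_0)>0$ at some $r_0>0$, and let $c=\beta(r_0)>0$. Then $N>(N+2)c+c(1+c)\tan^2r$ on $[0,r_0]$. Hence $\beta(0)>c$, and $\beta'>0$ at the first point where $\beta=c$, which is impossible.

Now suppose $j'(r_0)<0$ at some $r_0>0$. Let $c=j(r_0)$ and
\[
z(r)=(N+2)c+N-\tau+c(1-c)\tan^2r.
\]
By \eqref{ric2}, $j'\tan r=w-z$ wherever $j=c$. In particular $z(r_0)>w(r_0)$. Let $(r_1,r_0)$ be the maximal interval to the left of $r_0$ on which $j>c$. Then $z(r_1)\le w(r_1)$. If $r_1>0$ this holds because $j'(r_1)\ge0$, and if $r_1=0$ it holds because $w(0)-z(0)=(N+2)(j(0)-c)$. Since $w$ is nondecreasing, $z$ must increase somewhere, and so $0<c<1$.

As $r\to R$, \eqref{positive} shows that $j\to\infty$ if $R<\pi/2$ and $j\to1$ if $R=\pi/2$. So there is a first point $r_2\in(r_0,R)$ with $j(r_2)=c$, and there $z(r_2)\le w(r_2)$. It follows that there are points $r_-\in(r_1,r_0)$ and $r_+\in(r_0,r_2)$ at which $z/w>1$, with $(z/w)'(r_-)>0>(z/w)'(r_+)$. By \eqref{wprime},
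\[
\Big(\frac zw\Big)'=\frac{\tan r}{w\cos^2r}\Big(2c(1-c)-(j+\beta)z\cos^2r\Big).
\]
Since $j(r_-)>c>j(r_+)$, the function $\Xi=(c+\beta)z\cos^2r$ satisfies
\[
\Xi(r_-)<2c(1-c)<\Xi(r_+).
\]
Now $z\cos^2r=c(1-c)+C\cos^2r$ for a constant $C$. As $0<c+\beta<2$, the second inequality forces $C>0$. But then $\Xi$ is a product of positive nonincreasing functions, a contradiction.
\end{proof}

\begin{lemma}\label{le:est}
If $\tau\le N$, then on $[0,R)$
\[
w\ge2,\qquad0<k\le w,\qquad k-k(0)\le\frac w2,\qquad k'\le\frac12wk\tan r.
\]
\end{lemma}

\begin{proof}
Write $W=w+\tau$, which is positive by Lemma \ref{le:w}. By \eqref{system},
\[
-(y'\sin^{N+1}r)'=\Big(1-\frac{N-\tau}w\Big)\ell\sin^{N+1}r,
\]
and the factor in parentheses is nondecreasing. Integrating and using \eqref{ell}, we get
\begin{equation}\label{yprime}
-y'\le\Big(1-\frac{N-\tau}w\Big)\frac{\ell'}N\le\frac{\ell'}N,\qquad\text{and so}\qquad j\le\frac{(W-N)\beta}N\le\frac w{N+2}.
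\end{equation}
Integrate once more, and use $\ell(0)=\gamma/N$ and $\ell(R)\le\ell(\pi/2)$:
\[
\frac1w\le\frac{y(0)}{\ell(0)}\le\int_0^{\pi/2}\sin^{N-1}t\,dt-\frac1N=\int_0^{\pi/2}(1-\cos t)\sin^{N-1}t\,dt\le\frac12.
\]
For $N\ge5$, Wallis's inequality gives
\[
\int_0^{\pi/2}\sin^{N-1}t\,dt\le\sqrt{\frac\pi{2(N-1)}}\le\sqrt{\frac2N}\le\frac14+\frac2N.
\]
Therefore, in all dimensions,
\begin{equation}\label{wlower}
w\ge2\qquad\text{and}\qquad(N+4)w\ge4N.
\end{equation}
By \eqref{ric2}, $k(0)=(W(0)+2)/(N+2)>2/(N+2)$. Together with \eqref{yprime}, this gives $0<k\le1+w/4\le w$ and
\[
k-k(0)\le1+\frac{w-2}{N+2}\le\frac w2.
\]

For the last assertion, put $T=\tan^2r$ and let a dot denote $\cot r\,d/dr$, an operator that preserves smooth even functions. We show $\dot k<wk/2$. Equation \eqref{ric2} says
\[
T\dot k=Tj(j-1)-(N+2)j+W-N.
\]
Differentiate it, using $\dot T=2(1+T)$ and $\dot w=(j+\beta)w$, and then subtract twice the equation itself. The result is
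\begin{equation}\label{second}
T\ddot k+\big(N+4+T(1-2j)\big)\dot k=Y,
\end{equation}
where $Y=2k(j+N)-2W+(j+\beta)w$.

We claim $Y<(N+4)wk/2$. Note that $0\le j+\beta\le k$, by \eqref{wprime} and Lemma \ref{le:w}. If $j\ge0$, then \eqref{yprime} gives $W\ge Nk$, so that $Y\le2kj+wk\le\frac32wk$. If $j<0$, use instead the consequence $j+\beta\le W/(N+2)$ of \eqref{yprime}. It gives
\[
Y<2Nk+(w-2N-4)(j+\beta)\le\max(2N,w)\,k,
\]
and the claim follows from \eqref{wlower}.

At $r=0$, equation \eqref{second} now shows that $\dot k<wk/2$. Suppose there were a first point at which $\dot k=wk/2$. At that point $\ddot k\ge(j+\beta+w/2)\dot k$, and hence
\[
Y\ge\Big(N+4+T\big(1-j+\beta+\tfrac w2\big)\Big)\dot k\ge\frac{N+4}2\,wk,
\]
since $j\le w/2$. This contradicts the claim.
\end{proof}

\end{document}
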